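\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ip}[2]{\langle #1,\, #2\rangle}

\begin{document}

\title{Prolongations and the least degree of an equation for border rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to logarithmic factors, the least degree of a nonzero polynomial vanishing on all $n\times n\times n$ tensors of rank at most $r$. This degree is $r+1$ when $r<n$. We show that it is $r^{3/2}$, up to a power of $\log n$, when $Cn\log^4 n\le r\le n^2/24$. The proof bounds the number of nonzero prolongations of every graded piece of the ideal of the Segre variety. As an application, we obtain the same estimates for sums of cubes of linear forms.
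\end{abstract}

\maketitle

\section{Introduction}

The \emph{border rank} of a tensor is a basic measure of the complexity of a bilinear map. To prove that a tensor has border rank greater than $r$ is to show that some equation of a secant variety does not vanish on it. We are interested in how large the degree of such an equation has to be.

\begin{defn}
Let $X\subset \cc^n\otimes\cc^n\otimes\cc^n$ be the Segre cone of tensors of rank at most one, and let $X^{\{r\}}$ be the Zariski closure of the set of sums of $r$ points of $X$. We write $\delta(n,r)$ for the least degree of a nonzero polynomial vanishing on $X^{\{r\}}$, and set $\delta(n,r)=\infty$ if there is none.
\end{defn}

It is known that $\delta(n,r)\ge r+1$ \cite{LM1,SU}, and minors of a flattening give equality for $r<n$. The variety $X^{\{r\}}$ remains proper until $r$ is about $n^2/3$, and it is the range $n\ll r\ll n^2$ that matters for complexity theory. In this range we know of no published lower bound better than $r+1$. Larger bounds have been obtained in individual small formats by Landsberg and Manivel \cite{LM2} and by Hauenstein, Ikenmeyer and Landsberg \cite{HIL}. In the other direction, Kumar and Volk \cite{KV} proved that $\delta(n,r)\le n^4$ for $r\le n^2/300$. The same quantity appears in work of Kaski and Micha{\l}ek \cite{KM} and Lee \cite{Lee} on asymptotic rank. Our main result determines its order of growth up to logarithmic factors.

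\begin{thm}\label{thm: main}
There are absolute constants $c,C>0$ such that
\[
c\,\frac{r^{3/2}}{\log^{13/2} n}\;\le\;\delta(n,r)\;\le\;216\,r^{3/2}.
\]
The lower bound holds for all $r\ge Cn\log^4 n$, and the upper bound holds for all $1\le r\le n^2/24$.
\end{thm}

Thus for $r=\lfloor n^{\theta}\rfloor$ the least degree is $n^{\theta+o(1)}$ if $0<\theta<1$, and it is $n^{3\theta/2+o(1)}$ if $1<\theta<2$. The exponent jumps at $\theta=1$. Indeed $\delta(n,n-1)=n$, while the least degree is already at least a constant times $n^{3/2}/\sqrt{\log n}$ at $r=\lceil Cn\log^4n\rceil$. Minors of matrices of linear forms are known to give no equations once $r$ exceeds a constant multiple of $n$ \cite{Buc,EGOW}, and nonlinear constructions have recently been developed to get around this \cite{DM,Lov}. Theorem \ref{thm: main} applies to every equation, however it is constructed.

The upper bound is the dimension count of \cite{KV}, applied to a small subtensor. The substance of the theorem is the lower bound, and it rests on prolongations. Recall that the $j$-th \emph{prolongation} $A^{(j)}$ of a space $A$ of forms of degree $m$ consists of the forms of degree $m+j$ whose part derivatives of order $j$ all lie in $A$. Let $I=I(X)$. Extending a lemma of \cite{LM1}, Sidman and Sullivant \cite{SS} used polarization to identify prolongations of the lowest graded piece of an ideal with pieces of its symbolic powers and of its secant ideals. In our setting their result says that the equations of $X^{\{r\}}$ of degree $r+1$ form the space $(I_2)^{(r-1)}$. To reach equations of higher degree we prolong all of the graded pieces of $I$, and we find the degree in which the prolongations die out.

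\begin{thm}\label{thm: prolong}
There are absolute constants $c,C>0$ with the following properties. If $e\ge1$ and a prolongation of $I_{e+1}$ contains a nonzero form of degree $d$, then
\[
d\le C\left(e^3\log^{13}n+en\log^3 n\right).
\]
Conversely, for $1\le e\le n$ some prolongation of $I_{e+1}$ contains a nonzero form of degree at least $c(e^3+en)$, provided $n\ge2$.
\end{thm}

Theorem \ref{thm: prolong} says that a form of degree $d$ can be differentiated roughly $\min(d^{1/3},d/n)$ times along a suitable rank one tensor without becoming zero. Such a step turns an equation of $X^{\{r\}}$ into an equation of $X^{\{r-1\}}$. The degree is used up after roughly $d^{2/3}+n\log d$ steps, and this bounds $r$.

The proof of Theorem \ref{thm: prolong} has two parts. We first replace the given form by an invariant of three special linear groups. This uses the solution of Horn's problem \cite{Kly,KT} and a quantum error-correcting code of Cleve, Gottesman and Lo \cite{CGL}. We then prove a recursive inequality for the norms of the partial symmetrizations of the invariant.

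The remaining sections follow this plan. In Section \ref{sec:direct} we interpret the prolongations of $I_{e+1}$ through polarization and simplify the representation type of a form lying in one of them. Section \ref{sec:inv} constructs the invariant, and Section \ref{sec:rec} proves the inequality. Both theorems are deduced in Section \ref{sec:secant}. We treat cubic forms in Section \ref{sec:cubic}.

\section*{Notations and Conventions}

We work over $\cc$ and assume that $n\ge 2$. The letters $c$ and $C$ denote positive absolute constants, which may change from one occurrence to the next. Vector spaces are finite dimensional and carry Hermitian inner products $\ip{\cdot}{\cdot}$.

Let $V=V_1\otimes V_2\otimes V_3$. A form of degree $d$ is an element of $S^dV$, viewed as a function on $V^*$, and $X\subset V^*$ is the set of tensors of rank at most one. We put $X^{\{0\}}=\{0\}$. The derivative of $F$ in the direction $T\in V^*$ is $\partial_TF$. Unless we say otherwise, $\dim V_i=n$.

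The $d$ factors of $V^{\otimes d}$ are called \emph{slots}. If $Y$ is a tensor factor of $V$ and $\sigma\in\Sy_d$, then $\sigma^Y$ is the unitary operator that permutes the $d$ copies of $Y$ and leaves the other factors in place. Thus $\sigma^V=\sigma^{V_1}\sigma^{V_2}\sigma^{V_3}$. We identify partitions with Young diagrams and write $S_\lambda$ for Schur functors. See \cite{FH} for Schur--Weyl duality and the branching rule.

\section{Prolongations and Rank One Directions}\label{sec:direct}

This section translates membership in a prolongation of $I_{e+1}$ into a condition on derivatives along $X$. We then use the resulting closure properties to pass from an arbitrary form to one whose Young diagrams are not far from rectangles.

\subsection{Prolongations and polarization}

The \emph{polarization} of $F\in S^dV$ is the symmetric tensor $\bF\in V^{\otimes d}$, viewed as a multilinear form on $V^*$, with $\bF(T,\dots,T)=F(T)$. For $1\le k\le d$ let $\Sy_k$ act on the first $k$ slots, and define the orthogonal projections
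\[
\Pi_k^{V_i}=\frac1{k!}\sum_{\sigma\in\Sy_k}\sigma^{V_i},
\qquad
\Pi_k=\Pi_k^{V_1}\Pi_k^{V_2}\Pi_k^{V_3}.
\]
The next lemma adapts the descriptions of prolongation in Section 2 of \cite{SS}.

\begin{lemma}\label{lem: equiv}
Let $F\in S^dV$ and $0\le e<d$. The following are equivalent:
\begin{enumerate}
\item $F$ lies in the prolongation $(I_{e+1})^{(d-e-1)}$.
\item $\partial_x^{e+1}F=0$ for every $x\in X$.
\item $\Pi_{e+1}\bF=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider $\bF(x,\dots,x,T_1,\dots,T_{d-e-1})$, with $e+1$ copies of $x\in X$. Up to nonzero constants, this is both the value at $x$ of $\partial_{T_1}\cdots\partial_{T_{d-e-1}}F$ and the polarization of $\partial_x^{e+1}F$. So (1) and (2) each say that it always vanishes. The tensors $x^{\otimes(e+1)}$ with $x\in X$ span $S^{e+1}V_1^*\otimes S^{e+1}V_2^*\otimes S^{e+1}V_3^*$, so (3) says the same.
\end{proof}

By Euler's formula and the theorem of Zariski and Nagata, these conditions also say that $F$ belongs to the symbolic power $I^{(d-e)}$.

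\begin{defn}
The \emph{rank one degree} $e(F)$ of a nonzero form $F$ is the largest $k$ such that $\partial_x^kF\ne0$ for some $x\in X$. We write $P_e$ for the graded space of all polynomials killed by $\partial_x^{e+1}$ for every $x\in X$.
\end{defn}

Since $X$ spans $V^*$, a nonzero form of positive degree has $e(F)\ge1$.

\begin{ex}\label{ex: det}
Let $\Delta$ be the determinant of one $n\times n$ slice of the tensor. A determinant is an affine function along any rank one direction. So $\Delta^e$ is a form of degree $en$ in $P_e$. \qed
\end{ex}

Part (2) of the following lemma is the pigeonhole argument used for Theorem 4.1 of \cite{SS}. Part (3) expresses the fact that $X^{\{r\}}$ is the join of $X$ and $X^{\{r-1\}}$.

\begin{lemma}\label{lem: basic}
\begin{enumerate}
\item The space $P_e$ is stable under partial derivatives and under $\GL(V_1)\times\GL(V_2)\times\GL(V_3)$.
\item If $F\in P_e$ and $T$ has rank at most $\rho$, then $\partial_T^{\rho e+1}F=0$.
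\item If $F$ vanishes on $X^{\{r\}}$ with $r\ge1$, and $x\in X$, then every $\partial_x^jF$ vanishes on $X^{\{r-1\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Derivatives commute and the group preserves $X$, which gives (1). For (2), write $T=x_1+\dots+x_\rho$. Each monomial in the expansion of $(\partial_{x_1}+\dots+\partial_{x_\rho})^{\rho e+1}$ contains some $\partial_{x_i}^{e+1}$. For (3), note that if $T\in X^{\{r-1\}}$ then $F(T+tx)=0$ for all $t$.
\end{proof}

\subsection{Trimming Young diagrams}

A form $F\in S^dV$ has \emph{type} $(\lambda^1,\lambda^2,\lambda^3)$ if it lies in the isotypic component of $S_{\lambda^1}V_1\otimes S_{\lambda^2}V_2\otimes S_{\lambda^3}V_3$. Equivalently, for each $i$ the tensor $\bF$ is $\lambda^i$-isotypic for the action $\sigma\mapsto\sigma^{V_i}$ of $\Sy_d$. By Lemma \ref{lem: basic}, the space $P_e$ contains the isotypic components of its elements.

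Whether $P_e$ contains a nonzero form of a given type does not depend on the dimensions of the $V_i$, as long as $\dim V_i$ is at least the number of rows of $\lambda^i$. Indeed, a highest weight vector involves only the basis vectors indexed by these rows, and unused variables do not affect the rank one degree.

\begin{lemma}\label{lem: trim}
Suppose that $P_e$ contains a nonzero form $F$ of type $(\lambda^1,\lambda^2,\lambda^3)$. Fix $i$ and a diagram $\mu\subseteq\lambda^i$. Then $P_e$ contains a nonzero form of some type $(\mu^1,\mu^2,\mu^3)$ with $\mu^i=\mu$ and $\mu^j\subseteq\lambda^j$ for all $j$.
\end{lemma}

\begin{proof}
It suffices to treat the case in which $\mu$ is obtained by removing one box. Let $d=\deg F$, and let $\pi\in\cc[\Sy_{d-1}]$ be the central idempotent attached to $\mu$. Suppose that $\pi^{V_i}\bF=0$. Since $\bF$ is symmetric, $(\sigma\pi\sigma^{-1})^{V_i}\bF=\sigma^V\pi^{V_i}\bF=0$ for all $\sigma\in\Sy_d$. The sum $\sum_\sigma\sigma\pi\sigma^{-1}$ is central in $\cc[\Sy_d]$. By the branching rule it has positive trace on the irreducible representation $\lambda^i$, so it acts there by a positive scalar. This forces $\bF=0$, a contradiction.

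Hence $\pi^{V_i}\bF\ne0$. Contracting the last slot, we find a first derivative of $F$ with a nonzero isotypic component whose $i$-th diagram is $\mu$. This component lies in $P_e$, and its other diagrams are contained in those of $F$ by the branching rule.
\end{proof}

From now on let $H=1+\frac12+\dots+\frac1n$, so that $H\le C\log n$.

\begin{prop}\label{prop: boxes}
Suppose that $P_e$ contains a nonzero form of degree $d\ge1$. Then it contains a nonzero form of degree $d_0$ and type $(\lambda^1,\lambda^2,\lambda^3)$ such that
\begin{enumerate}
\item $d_0$ is a power of two and $d_0\ge d/(2H^3)$;
\item each $\lambda^i$ fits in a rectangle with at most $n$ rows and at most $2H^2d_0$ boxes.
\end{enumerate}
\end{prop}

\begin{proof}
A diagram $\lambda$ with at most $n$ rows satisfies $|\lambda|\le H\max_j j\lambda_j$, so it contains a rectangle with at least $|\lambda|/H$ boxes. Start with an isotypic form of degree $d$. Use Lemma \ref{lem: trim} to trim the first diagram to such a rectangle, then the second, and then the third. The successive degrees satisfy $d_1\ge d/H$, $d_2\ge d_1/H$ and $d_3\ge d_2/H$. Trim once more, down to the largest power of two $d_0\le d_3$. The $i$-th diagram now lies in a rectangle with $d_i\le H^2d_3\le 2H^2d_0$ boxes.
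\end{proof}

\section{Constructing Invariants}\label{sec:inv}

Our estimate for the rank one degree will apply to invariants of $\SL(V_1)\times\SL(V_2)\times\SL(V_3)$. In this section we build such an invariant from several copies of the form given by Proposition \ref{prop: boxes}. The copies are functions of different tensors, and we use a code to pack these tensors into a single one.

\subsection{Invariants in tensor powers}

For $J=\{j_1<\dots<j_m\}\subset\{1,\dots,h\}$, let $\Omega_J$ be the Schubert variety of $m$-planes in $\cc^h$ that meet $\cc^{j_a}$ in dimension at least $a$ for each $a$. Its codimension is the number of pairs $i<j$ with $i\in J$ and $j\notin J$. We use the following theorem of Klyachko \cite{Kly} and Knutson and Tao \cite{KT}. See \cite{Bel,Ful} for the statement with any number of factors.

\begin{thm}\label{thm: horn}
Let $\lambda^1,\dots,\lambda^s$ be partitions with at most $h$ parts, and suppose that $h$ divides $\sum_t|\lambda^t|$. Then $\bigotimes_t S_{\lambda^t}\cc^h$ contains a nonzero $\SL_h$-invariant if and only if
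\[
h\sum_{t=1}^s\sum_{j\in J_t}\lambda^t_j\le m\sum_{t=1}^s|\lambda^t|
\]
for all $0<m<h$ and all $m$-element sets $J_1,\dots,J_s$ such that the product of the classes $[\Omega_{J_t}]$ is nonzero.
\end{thm}

\begin{lemma}\label{lem: rect}
Let $\lambda$ have at most $h/2$ rows and at most $w$ columns. If $s|\lambda|\ge2hw$ and $h$ divides $s|\lambda|$, then $(S_\lambda\cc^h)^{\otimes s}$ contains a nonzero $\SL_h$-invariant.
\end{lemma}

\begin{proof}
Let $J$ have $m$ elements, with $0<m<h$. A difference $\lambda_i-\lambda_j$ is at most $w$, and it is positive only if $i<j$. Therefore
\[
h\sum_{j\in J}\lambda_j-m|\lambda|
=\sum_{i\in J,\,j\notin J}(\lambda_i-\lambda_j)
\le 2w\codim\Omega_J-\sum_{i\in J,\,j\notin J}|\lambda_i-\lambda_j|.
\]
The number $|\lambda_i-\lambda_j|$ counts the columns of $\lambda$ that meet exactly one of the rows $i$ and $j$. Consider a column of length $\ell\le h/2$. Let $x$ and $y$ be the proportions of the elements of $J$ and of its complement that are at most $\ell$. The column contributes $m(h-m)(x+y-2xy)$ to the last sum. Now $\ell/h$ is a weighted mean of $x$ and $y$, and by symmetry we may assume that $y\le\ell/h\le x$. Then
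\[
x+y-2xy=y+x(1-2y)\ge\frac\ell h+y\left(1-\frac{2\ell}h\right)\ge\frac\ell h.
\]
So the last sum is at least $m(h-m)|\lambda|/h$.

If the product of the classes $[\Omega_{J_t}]$ is nonzero, then their codimensions add up to at most $m(h-m)$. Summing over $t$ gives
\[
h\sum_{t}\sum_{j\in J_t}\lambda_j-ms|\lambda|\le m(h-m)\left(2w-\frac{s|\lambda|}h\right)\le0,
\]
and Theorem \ref{thm: horn} applies.
\end{proof}

\subsection{Codes}

Let $U_1,U_2,U_3$ be spaces of the same dimension $q$.

\begin{defn}\label{defn: code}
A subspace $E\subseteq U_1\otimes U_2\otimes U_3$ is a \emph{code} if it satisfies the following conditions.
\begin{enumerate}
\item If $L$ is an endomorphism of one of the factors $U_i$, then $\ip{\xi}{L\eta}=\frac{\tr L}{q}\ip{\xi}{\eta}$ for all $\xi,\eta\in E$.
\item If $\gamma\in\Sy_3$ is a $3$-cycle, then $\ip{\xi}{\gamma^{U_1}(\gamma^{-1})^{U_2}\eta}=0$ for all $\xi,\eta\in E^{\otimes3}$.
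\end{enumerate}
\end{defn}

Condition (1) is a form of the Knill--Laflamme condition for quantum error correction \cite{KL}. When $E$ is a line, condition (2) is the vanishing of an invariant studied by Kempe \cite{Kempe}. The vectors $\chi_t$ below come from \cite{CGL}.

\begin{lemma}\label{lem: code}
For every even $s\ge2$ there is a code with $q=3(s+1)$ that has a basis $\xi_1,\dots,\xi_s$ of tensors of rank at most $2q$.
\end{lemma}

\begin{proof}
Let $p=s+1$. Using orthonormal bases $b_x$ of $\cc^p$ and $b'_x$ of $\cc^3$, set
\[
\chi_t=\frac1{\sqrt p}\sum_{x\in\zz/p}b_x\otimes b_{x+t}\otimes b_{x+2t},
\qquad
\epsilon=\frac1{\sqrt6}\sum_{\sigma\in\Sy_3}\operatorname{sgn}(\sigma)\,b'_{\sigma(1)}\otimes b'_{\sigma(2)}\otimes b'_{\sigma(3)}.
\]
Take $U_i=\cc^p\otimes\cc^3$ and $\xi_t=\chi_t\otimes\epsilon$ for $1\le t\le s$. These tensors have rank at most $6p=2q$.

Since $p$ is odd, any two of the indices $x,x+t,x+2t$ determine both $x$ and $t$. So for $L$ acting on one factor, $\ip{\chi_t}{L\chi_{t'}}$ equals $(\tr L)/p$ if $t=t'$ and is zero otherwise. Similarly $\ip{\epsilon}{L\epsilon}=(\tr L)/3$. It follows that the $\xi_t$ are orthonormal and that (1) holds.

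For (2) it is enough to check the vanishing for $\xi=\eta=\epsilon^{\otimes3}$. Contracting $\epsilon$ with its conjugate in the third factor gives the operator $(1-\tau)/6$ on $\cc^3\otimes\cc^3$, where $\tau$ is the flip. So the inner product equals
\[
6^{-3}\sum_{J\subseteq\{1,2,3\}}(-1)^{|J|}\tr(\pi\tau_J).
\]
Here $\pi=(\gamma,\gamma^{-1})$ permutes six copies of $\cc^3$, and $\tau_J$ flips the two copies in each slot belonging to $J$. For $|J|=0,1,2,3$ the permutation $\pi\tau_J$ has $2,1,2,3$ cycles respectively. The sum is therefore $9-3\cdot3+3\cdot9-27=0$.
\end{proof}

Put $W_i=V_i\otimes U_i$ and $W=W_1\otimes W_2\otimes W_3$, so that $V\otimes E\subseteq W$. The rank one degree of a form in $S^NW$ will always refer to this decomposition of $W$ into three factors.

\begin{prop}\label{prop: invariant}
Suppose that $P_e$ contains a nonzero form of degree $d\ge1$, and let $d_0$ be as in Proposition \ref{prop: boxes}. Let $s$ be the power of two with $16H^2\le s<32H^2$, and put $N=sd_0$. Let $E$ be the code of Lemma \ref{lem: code}. Then, after replacing the $V_i$ by suitable spaces of dimension less than $4n$, there is a nonzero form $\Psi\in S^N(V\otimes E)$ that is invariant under $\SL(V_1)\times\SL(V_2)\times\SL(V_3)$ and satisfies $e(\Psi)\le2qse$.
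\end{prop}

\begin{proof}
Suppose that the rectangle containing $\lambda^i$ in Proposition \ref{prop: boxes} has $\ell_i$ rows and $w_i$ columns. Let $h_i$ be the power of two with $2\ell_i\le h_i<4\ell_i$, and replace $V_i$ by $\cc^{h_i}$. The space $P_e$ still contains a copy $M$ of $S_{\lambda^1}V_1\otimes S_{\lambda^2}V_2\otimes S_{\lambda^3}V_3$. We have $2h_iw_i\le16H^2d_0\le N$. Since $N$ and $h_i$ are powers of two, $h_i$ divides $N$. By Lemma \ref{lem: rect}, there is a nonzero invariant $\Psi$ in
\[
M^{\otimes s}\subseteq\bigotimes_{t=1}^sS^{d_0}(V\otimes\xi_t)\subseteq S^N(V\otimes E).
\]

For $T\in W^*$ let $T(\xi_t)\in V^*$ be its contraction with $\xi_t$. As a function on $W^*$, the form $\Psi$ is a linear combination of products $F_1(T(\xi_1))\cdots F_s(T(\xi_s))$ with $F_t\in P_e$. If $x\in W^*$ has rank one, then $x(\xi_t)$ has rank at most that of $\xi_t$, which is at most $2q$. By Lemma \ref{lem: basic}(2), each of the $s$ factors has degree at most $2qe$ along any line with direction $x$.
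\end{proof}

\section{The Rank One Degree of an Invariant}\label{sec:rec}

The goal of this section is the following lower bound, which involves no logarithms.

\begin{thm}\label{thm: inv}
Let $E$ be a code with $q\ge30$, and suppose that $\dim V_i\le h$ for each $i$. If $N\ge1$ and $\Psi\in S^N(V\otimes E)$ is a nonzero invariant of $\SL(V_1)\times\SL(V_2)\times\SL(V_3)$, then
\[
e(\Psi)\ge K:=\left\lfloor\min\left(\frac{N^{1/3}}4,\ \frac{qN}{6h}\right)\right\rfloor .
\]
\end{thm}

There is nothing to prove if $K\le1$, so we assume throughout that $N\ge512$. Let $v\in(V\otimes E)^{\otimes N}\subseteq W^{\otimes N}$ be the polarization of $\Psi$, scaled to have length one. The projections $\Pi_k$ now refer to the factors $W_i$. Put
\[
f_k=\Pi_kv,\qquad p_k=\|f_k\|^2 .
\]
Then $1=p_1\ge p_2\ge\cdots$, and by Lemma \ref{lem: equiv} we must show that $p_K>0$. We will do so by bounding the ratios
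\[
u_k=k^2p_k/p_{k-1}
\]
from below. The number $p_2$ is the acceptance probability of the product test of Harrow and Montanaro \cite{HM}, and ratios of a similar kind are used for two tensor factors in the theory of composite bosons \cite{COW}.

The vector $\Pi_k^{W_1}\Pi_k^{W_2}v$ is fixed by $\sigma^{W_1}$, $\sigma^{W_2}$ and $\sigma^W$ for $\sigma\in\Sy_k$, and hence also by $\sigma^{W_3}$. The same holds for any pair of factors, so
\begin{equation}\label{eq: two}
f_k=\Pi_k^{W_i}\Pi_k^{W_j}v\qquad(i\ne j).
\end{equation}

Let $h_i=\dim V_i$. Since there is a nonzero invariant, $h_i$ divides $N$. Define
\[
a_i=\frac{N/h_i-h_i}{qN},\qquad \kappa=a_1+a_2+a_3,\qquad \omega=a_1a_2+a_1a_3+a_2a_3 .
\]
We have $|a_i|\le1/q$, so $|\kappa|\le1/10$ and $|\omega|\le1/300$.

\subsection{Transpositions}

Call a vector of $W^{\otimes N}$ \emph{encoded at $l$} if it lies in the subspace obtained by replacing $W$ by $V\otimes E$ in slot $l$.

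\begin{lemma}\label{lem: swap}
Let $f,g\in W^{\otimes N}$, and fix a slot $k$.
\begin{enumerate}
\item If $f$ is invariant under $\SL(V_i)$, then $\sum_{l\ne k}(k\,l)^{V_i}f=qNa_i\,f$.
\item If $f$ and $g$ are encoded at $l\ne k$, then $\ip{f}{(k\,l)^{W_i}g}=\frac1q\ip{f}{(k\,l)^{V_i}g}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $L_{xy}^{(l)}$ for a matrix unit acting on the copy of $V_i$ in slot $l$. Then $(k\,l)^{V_i}=\sum_{x,y}L^{(k)}_{xy}L^{(l)}_{yx}$ for $l\ne k$, while the same expression for $l=k$ equals $h_i$. Invariance says that $\sum_{l=1}^N L_{yx}^{(l)}f=\delta_{xy}(N/h_i)f$. So the sum in (1) is $(N/h_i-h_i)f$.

For (2), write $(k\,l)^{W_i}=(k\,l)^{V_i}(k\,l)^{U_i}$ and expand $(k\,l)^{U_i}$ in matrix units of $U_i$ in the same way. By Definition \ref{defn: code}(1), the matrix unit $L^{(l)}_{yx}$ may be replaced by $\delta_{xy}/q$ in the inner product. This replaces $(k\,l)^{U_i}$ by $1/q$.
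\end{proof}

\begin{lemma}\label{lem: moments}
Let $i,j\in\{1,2,3\}$, not necessarily distinct.
\begin{enumerate}
\item For $1\le k\le N/2$ we have $\left|\ip{f_k}{(k\ k{+}1)^{W_i}f_k}-a_ip_k\right|\le kp_k/N$.
\item The number $m_{ij}=\ip{v}{(1\,2)^{W_i}(1\,3)^{W_j}v}$ is real, and $|m_{ij}-a_ia_j|\le1/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The vector $f_k$ is invariant under $\SL(V_i)$, is symmetric in the slots $l>k$, and is encoded at each of them. By Lemma \ref{lem: swap},
\begin{align*}
(N-k)\ip{f_k}{(k\ k{+}1)^{W_i}f_k}
&=\frac1q\sum_{l>k}\ip{f_k}{(k\,l)^{V_i}f_k}\\
&=Na_ip_k-\frac1q\sum_{l<k}\ip{f_k}{(k\,l)^{V_i}f_k}.
\end{align*}
The last sum has absolute value at most $kp_k$. So the error in (1) is at most $(k|a_i|+k/q)p_k/(N-k)\le4kp_k/(qN)$.

\medskip
\noindent(2) Apply Lemma \ref{lem: swap}(2) first in slot $2$ and then in slot $3$. This gives $q^2m_{ij}=\ip{(1\,2)^{V_i}v}{(1\,3)^{V_j}v}$. By Lemma \ref{lem: swap}(1) and the symmetry of $v$,
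\begin{align*}
q^2N^2a_ia_j&=\sum_{l,l'\ne1}\ip{(1\,l)^{V_i}v}{(1\,l')^{V_j}v}\\
&=(N-1)(N-2)\,q^2m_{ij}+(N-1)\ip{(1\,2)^{V_i}v}{(1\,2)^{V_j}v}.
\end{align*}
The last inner product is real and lies in $[-1,1]$. Hence $m_{ij}$ is real, and
\[
|m_{ij}-a_ia_j|\le\frac1{q^2}\left(\frac{3N-2}{(N-1)(N-2)}+\frac1{N-2}\right)\le\frac1N. \qedhere
\]
\end{proof}

\subsection{A recursion for the norms}

We first compute the initial value. This is the only place where the second condition in the definition of a code is needed.

\begin{lemma}\label{lem: initial}
We have $p_3>0$ and
\[
u_3\ge1+2\kappa+\frac{2\omega}{1+\kappa}-\frac{42}N .
\]
\end{lemma}

\begin{proof}
Let $m_i=\ip{v}{(1\,2)^{W_i}v}$, so that $|m_i-a_i|\le1/N$ by Lemma \ref{lem: moments}(1). By (\ref{eq: two}),
\[
(k!)^2p_k=\sum_{\sigma,\tau\in\Sy_k}\ip{v}{\sigma^{W_1}\tau^{W_2}v}.
\]
Think of each term as a function of the triple $(\sigma,\tau,1)$. Since $v$ is symmetric, its value does not change when all three permutations are multiplied on the left, or on the right, by the same element. For $k=2$ this gives $4p_2=1+m_1+m_2+m_3$.

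For $k=3$, let $t\ne t'$ denote transpositions and let $\gamma$ denote a $3$-cycle. Besides $(1,1)$, the pairs $(\sigma,\tau)$ fall into the following classes.
\begin{itemize}
\item The pairs $(t,1)$, $(1,t)$, $(t,t)$ give $m_1$, $m_2$, $m_3$, three times each.
\item The pairs $(\gamma,1)$, $(1,\gamma)$, $(\gamma,\gamma)$ give $m_{11}$, $m_{22}$, $m_{33}$, twice each.
\item The pairs $(t,t')$, $(\gamma,t)$, $(t,\gamma)$ give $m_{12}$, $m_{13}$, $m_{23}$, six times each.
\item The two pairs $(\gamma,\gamma^{-1})$ give zero, by Definition \ref{defn: code}(2).
\end{itemize}
Now set
\[
R=1+3\kappa+2\sum_ia_i^2+6\omega=(1+\kappa)(1+2\kappa)+2\omega .
\]
Lemma \ref{lem: moments} shows that $36p_3=R+\varepsilon$ and $4p_2=1+\kappa+\varepsilon'$, with $|\varepsilon|\le33/N$ and $|\varepsilon'|\le3/N$. Our bounds on $\kappa$, $\omega$ and $N$ give $4p_2\ge0.89$ and $0.79\le R/(1+\kappa)\le1.21$. Therefore
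\[
\left|u_3-\frac R{1+\kappa}\right|=\frac{|\varepsilon-\varepsilon'R/(1+\kappa)|}{4p_2}\le\frac{42}N .
\]
In particular $u_3>0$.
\end{proof}

The recursion comes from computing $p_{k+1}$ in four ways, once with all three factors and once with each pair.

\begin{prop}\label{prop: rec}
If $3\le k\le N/2$ and $p_k>0$, then
\[
(k-2)u_{k+1}\ge ku_k-2-k\kappa-\frac{3k^3}N .
\]
\end{prop}

\begin{proof}
Let $t_i=(k\ k{+}1)^{W_i}$. The group $\Sy_{k+1}$ is the union of two double cosets of $\Sy_k$, of sizes $k!$ and $k\cdot k!$. Hence
\[
(k+1)\,\Pi_{k+1}^{W_i}=\Pi_k^{W_i}(1+kt_i)\Pi_k^{W_i}.
\]
From the definition of $p_{k+1}$ and from (\ref{eq: two}) we obtain
\begin{align*}
(k+1)^3p_{k+1}&=\ip{f_k}{(1+kt_1)(1+kt_2)(1+kt_3)f_k},\\
(k+1)^2p_{k+1}&=\ip{f_k}{(1+kt_i)(1+kt_j)f_k}\qquad(i<j).
\end{align*}
Subtract the three equations of the second kind from the first. The products $t_it_j$ cancel, and we are left with
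\begin{equation}\label{eq: exact}
(k-2)(k+1)^2p_{k+1}=k^3\eta-k\sum_i\ip{f_k}{t_if_k}-2p_k,
\end{equation}
where $\eta=\ip{f_k}{t_1t_2t_3f_k}$.

To bound $\eta$, put $g_k=f_k$ and $g_l=(k\,l)^Wf_k$ for $k<l\le N$. Since $v$ is symmetric, $g_l$ is obtained by symmetrizing $v$ over the slots $1,\dots,k-1,l$ in each of the three factors. It follows that
\[
\|g_l\|^2=p_k,\qquad \ip{g_l}{f_{k-1}}=p_k,\qquad \ip{g_l}{g_{l'}}=\eta\quad(l\ne l').
\]
There are $m=N-k+1$ of these vectors. The Cauchy--Schwarz inequality for $\sum_lg_l$ and $f_{k-1}$ reads
\[
m^2p_k^2\le p_{k-1}\bigl(mp_k+m(m-1)\eta\bigr),
\]
and so $\eta\ge p_k^2/p_{k-1}-p_k/(N-k)$. Substitute this and Lemma \ref{lem: moments}(1) into (\ref{eq: exact}), and divide by $p_k$:
\[
(k-2)u_{k+1}\ge ku_k-\frac{k^3}{N-k}-k\kappa-\frac{3k^2}N-2 .
\]
For $3\le k\le N/2$ the two fractions add up to at most $3k^3/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: inv}]
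By Lemma \ref{lem: initial} we may assume that $K\ge4$. For $k\ge3$ with $p_{k-1}>0$, put
\[
y_k=\frac{u_k-1-(k-1)\kappa}{(k-1)(k-2)} .
\]
Lemma \ref{lem: initial} says that $y_3\ge\omega/(1+\kappa)-21/N$. Whenever Proposition \ref{prop: rec} applies, it says that
\[
y_{k+1}\ge y_k-\frac{3k^2}{(k-1)(k-2)N}\ge y_k-\frac{14}N .
\]
Suppose inductively that $4\le k\le K$ and $p_{k-1}>0$. Then $y_k\ge\omega/(1+\kappa)-14k/N$, so
\begin{equation}\label{eq: final}
u_k\ge1+(k-1)\kappa+(k-1)(k-2)\frac{\omega}{1+\kappa}-\frac{14k^3}N .
\end{equation}
Let $\beta=h/(qN)$, so that $a_i\ge-\beta$ for each $i$. Let $\kappa_+$ be the sum of those $a_i$ that are positive. Then $\kappa\ge\kappa_+-3\beta$ and $\omega\ge-2\beta\kappa_+$. Since $1+\kappa\ge1/2$, inequality (\ref{eq: final}) gives
\[
u_k\ge1-3k\beta+(k-1)\kappa_+(1-4k\beta)-\frac{14k^3}N .
\]
The definition of $K$ ensures that $k\beta\le1/6$ and $k^3\le N/64$. Thus $u_k>0$ and $p_k>0$, which completes the induction.
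\end{proof}

\section{Prolongations and Secant Varieties}\label{sec:secant}

We are now in a position to prove the two theorems of the introduction. We again take $\dim V_i=n$. Below we use the estimate $\binom ab\le(3a/b)^b$.

\begin{proof}[Proof of Theorem \ref{thm: prolong}]
Suppose that a prolongation of $I_{e+1}$ contains a nonzero form of degree $d$. This form lies in $P_e$ by Lemma \ref{lem: equiv}. Let $\Psi$ be the invariant of Proposition \ref{prop: invariant}, and note that $30\le q\le4s$. Theorem \ref{thm: inv} with $h=4n$ gives
\[
\min\left(\frac{(sd_0)^{1/3}}4,\ \frac{qsd_0}{24n}\right)<2qse+1\le3qse .
\]
So either $d_0\le48^3s^5e^3$ or $d_0\le72ne$. Since $s<32H^2$ and $d\le2H^3d_0$, we conclude that $d\le C(e^3H^{13}+enH^3)$.

For the converse, let $1\le e\le n$. Example \ref{ex: det} provides a form of degree $en>e$ in $P_e$. This suffices when $e$ is bounded by a constant, since then $e^3\le Cen$. So assume that $e\ge200$, and put $m=\lfloor e/20\rfloor$, $k=20m$ and $M=m^3>e$. For forms of degree $M$ on an $m\times m\times m$ subtensor, $F\mapsto\Pi_k\bF$ is a linear map
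\[
S^M\cc^M\longrightarrow(S^k\cc^m)^{\otimes3}\otimes S^{M-k}\cc^M .
\]
For $1\le j\le M$ we have $\dim S^j\cc^M/\dim S^{j-1}\cc^M\ge2-1/M\ge1.9$. On the other hand,
\[
(\dim S^k\cc^m)^3\le\binom{21m}m^3\le63^{3m}<1.9^{20m}.
\]
Hence the map has a nonzero kernel, and $P_e$ contains a nonzero form of degree $m^3\ge ce^3$. By Lemma \ref{lem: equiv}, both of our forms lie in prolongations of $I_{e+1}$. The one of larger degree proves the claim.
\end{proof}

\begin{thm}\label{thm: lower}
If a nonzero form of degree $d$ vanishes on $X^{\{r\}}$, then
\[
r\le C\left(d^{2/3}\log^{13/3}n+n(1+\log d)\log^3n\right).
\]
\end{thm}

\begin{proof}
Consider the decreasing function
\[
\phi(j)=j^{-1/3}\log^{13/3}n+j^{-1}n\log^3n .
\]
We claim that every nonzero form $G$ of degree $j\ge1$ satisfies $1\le C\,e(G)\,\phi(j)$. This is clear if $e(G)=j$. Otherwise $G$ lies in a prolongation of $I_{e(G)+1}$, and the claim follows from Theorem \ref{thm: prolong}.

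Let $F_0$ be the given form. For $0\le i<r$, choose $x_i\in X$ such that
\[
F_{i+1}=\partial_{x_i}^{e(F_i)}F_i\ne0 .
\]
By Lemma \ref{lem: basic}(3), the form $F_i$ vanishes on $X^{\{r-i\}}$. In particular it vanishes at the origin, so its degree $d_i$ is positive. Since $d_i-d_{i+1}=e(F_i)$, the claim gives
\[
1\le C(d_i-d_{i+1})\,\phi(d_i)\le C\sum_{j=d_{i+1}+1}^{d_i}\phi(j).
\]
Summing over $i$ yields $r\le C\sum_{j=1}^d\phi(j)$, which implies the stated bound.
\end{proof}

The matching upper bound uses the counting argument of Kumar and Volk \cite{KV}, with different parameters.

\begin{lemma}\label{lem: count}
Let $\psi:\cc^b\to\cc^M$ be given by cubic forms, where $1\le b\le M/8$. Then a nonzero form of degree at most $M$ vanishes on the image of $\psi$.
\end{lemma}

\begin{proof}
The polynomials of degree at most $M$ on $\cc^M$ form a space of dimension $\binom{2M}M\ge2^M$. Composition with $\psi$ maps it to the space of polynomials of degree at most $3M$ on $\cc^b$. This space has dimension
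\[
\binom{3M+b}b\le\left(\frac{3(3M+b)}{b}\right)^b\le75^{M/8}<2^M,
\]
because the middle expression increases with $b$. So the composition map has a nonzero kernel. The image of $\psi$ is a cone, so we may pass to a homogeneous component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $d=\delta(n,r)$. For the lower bound we may assume that $d\le r^{3/2}$. Then $r<n^2$, since every tensor has rank at most $n^2$, and so $\log d\le3\log n$. If $r$ is at least a sufficiently large constant times $n\log^4n$, then the second term in Theorem \ref{thm: lower} contributes at most $r/2$. Hence $r\le Cd^{2/3}\log^{13/3}n$, as required.

For the upper bound let $m=\lceil\sqrt{24r}\,\rceil$, so that $m\le n$ and $m\le6\sqrt r$. The tensors of format $m\times m\times m$ and rank at most $r$ form the image of a cubic map in $3mr\le m^3/8$ variables. Lemma \ref{lem: count} gives an equation for them of degree at most $m^3\le216\,r^{3/2}$. Applied to a fixed subtensor, it is an equation of $X^{\{r\}}$.
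\end{proof}

\begin{rmk}
Theorem \ref{thm: main} determines the exponent, but we have not determined $\delta(n,r)$ up to a constant factor. We also do not locate the jump within the interval $n\le r\le Cn\log^4n$. The logarithms enter through the trimming in Proposition \ref{prop: boxes} and through the sum $\sum1/j$ in Theorem \ref{thm: lower}. The cancellation leading to (\ref{eq: exact}) is special to three tensor factors, and we make no claim about tensors of higher order.
\end{rmk}

\section{Application to Cubic Forms}\label{sec:cubic}

The secant varieties of the cubic Veronese variety are the symmetric counterparts of the varieties $X^{\{r\}}$. Let $\delta_{\rm sym}(n,r)$ be the least degree of a nonzero polynomial on $S^3\cc^n$ that vanishes on all sums of $r$ cubes of linear forms. The prolongation argument of \cite{LM1,SS} gives $\delta_{\rm sym}(n,r)\ge r+1$, and catalecticant minors give equality for $r<n$. For large $r$ the growth is the same as for general tensors.

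\begin{cor}
There are absolute constants $c,C>0$ such that, for $Cn\log^4n\le r\le n^2/48$,
\[
c\,\frac{r^{3/2}}{\log^{13/2}n}\le\delta_{\rm sym}(n,r)\le512\,r^{3/2}.
\]
\end{cor}

\begin{proof}
The multiplication map $(\cc^n)^{\otimes3}\to S^3\cc^n$ is surjective. It sends a tensor of rank one to a product of three linear forms, which is a sum of four cubes by the identity
\[
24xyz=(x+y+z)^3+(x-y-z)^3+(-x+y-z)^3+(-x-y+z)^3 .
\]
So a nonzero equation for sums of $r$ cubes pulls back to a nonzero equation of $X^{\{\lfloor r/4\rfloor\}}$ of the same degree. Thus $\delta_{\rm sym}(n,r)\ge\delta(n,\lfloor r/4\rfloor)$, and the lower bound follows from Theorem \ref{thm: main}.

For the upper bound, restrict to $m=\lceil\sqrt{48r}\,\rceil\le n$ variables. Sums of $r$ cubes then depend on $mr$ parameters, and $M=\binom{m+2}3\ge m^3/6\ge8mr$. Lemma \ref{lem: count} gives an equation of degree at most $M\le m^3\le512\,r^{3/2}$.
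\end{proof}

\end{document}
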